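# The horizontal Sato–Tate law for composite moduli and the density of signs of Kloosterman sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kloosterman sum $S(1,1;c)$ takes each sign for a positive proportion of all moduli $c$, and that its signs equidistribute over $X^{1/u}$-friable squarefree $c\le X$ as $X\to\infty$ and then $u\to\infty$. For every $r\ge6$ we also prove the horizontal Sato–Tate law for products of $r$ primes in suitable boxes. The results extend to hyper-Kloosterman sums and use no automorphic forms. They follow from a new multilinear estimate in the modulus, built on the "paucity of large correlations" of Fouvry, Kowalski and Michel.

## 1. Introduction

For $\nu\ge2$ put
$$\mathrm{Kl}_\nu(a;c)=c^{-(\nu-1)/2}\sum_{x_1\cdots x_\nu\equiv a\ (c)}e\Big(\frac{x_1+\dots+x_\nu}{c}\Big),$$
so that $\mathrm{Kl}_2(1;c)=S(1,1;c)/\sqrt c$. For squarefree $c$,
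$$\mathrm{Kl}_\nu(1;c)=\prod_{p\mid c}\mathrm{Kl}_\nu\big(\overline{(c/p)}^{\,\nu};p\big).\tag{1}$$

Katz [Ka1] conjectured that $\mathrm{Kl}_2(1;p)$ follows the Sato–Tate law as $p$ varies. The version for composite moduli [FKMS, Conjecture 12.12] predicts that, for $c$ with $r$ prime factors, the sum is distributed like a product of $r$ independent Sato–Tate variables. The same model predicts that both signs have positive density among all moduli.

### Previous results

Michel [Mi] and Fouvry–Kowalski–Michel [FKM, §5.2] proved that *individual* factors in (1) equidistribute in suitable ranges. By inclusion–exclusion this gives information on the size of the product. It gives none on the sign, which depends on all the factors at once.

Using Kuznetsov's formula, Fouvry and Michel [FM] showed that each sign of $\mathrm{Kl}_2(1;c)$ occurs for $\gg X/\log X$ moduli $c\le X$ with at most 23 prime factors. Work of Sivak-Fischler, Matomäki, Xi, Zhang–Zhong, Xiao and Xiao–Li [XL] reduced 23 to 4. A preprint of Liu reports 3; see the account in [LZ].

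For unrestricted moduli, Xi [Xi] recently determined the order of magnitude of $\sum_{c\le X}|\mathrm{Kl}_2(1;c)|^\beta$ for all $\beta>0$; see also Jiang–Lau [JL]. Together with Kuznetsov's bound [Ku] and Hölder's inequality (with $\beta\to1^+$), this gives $\gg X(\log X)^{-0.197}$ moduli of each sign.

I know of no stronger count, and of no earlier proof of the predicted law on a box of moduli with a fixed number of prime factors.

### New results

Let $\mathcal S(X,u)$ be the set of squarefree $c\le X$ with no prime factor above $X^{1/u}$. For fixed $u$ we have $|\mathcal S(X,u)|\sim6\pi^{-2}\rho(u)X$, where $\rho$ is Dickman's function.

**Theorem 1.** *Let $\nu\ge2$ be even. For each choice of sign,*
$$\lim_{u\to\infty}\ \limsup_{X\to\infty}\left|\frac{\#\{c\in\mathcal S(X,u):\pm\mathrm{Kl}_\nu(1;c)>0\}}{|\mathcal S(X,u)|}-\frac12\right|=0.$$
*In particular, each sign occurs for $\gg_\nu X$ squarefree moduli $c\le X$ when $X$ is large.*

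The other results concern general families. Fix a connected almost simple algebraic group $G$, a maximal compact subgroup $K$, and the measure $\mu$ on conjugacy classes of $K$ induced by Haar measure. Suppose that for every large prime $p$ we are given a lisse $\ell$-adic sheaf $\mathcal F_p$ on $\mathbf G_m/\mathbf F_p$ such that:

* it is pure of weight 0, with conductor bounded independently of $p$;
* its arithmetic and geometric monodromy groups both equal $G$.

Let $\Theta_p(x)$ be the Frobenius class in $K$ at $x\in\mathbf F_p^\times$. For a nontrivial irreducible representation $\Lambda$ of $G$, put
$$f_{p,\Lambda}(x)=\frac{\operatorname{tr}\Lambda(\Theta_p(x))}{\dim\Lambda},\qquad f_{p,\Lambda}(0)=0.$$

By Katz [Ka2, Chapters 4 and 11], the pullback of the Kloosterman sheaf under $x\mapsto x^{-\nu}$ is such a family. It has $G=\mathrm{Sp}_\nu$ for even $\nu$, $G=\mathrm{SL}_\nu$ for odd $\nu$, and $\operatorname{tr}\Theta_p(x)=(-1)^{\nu-1}\mathrm{Kl}_\nu(\bar x^\nu;p)$.

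**Theorem 2.** *For each prime $q$ let $g_q:\mathbf F_q\to\mathbf C$ be any function with $|g_q|\le1$. Write $p$ for the largest prime factor of $c$. For $u\ge2$ and $X$ large in terms of $u$, $\Lambda$ and the family,*
$$\sum_{c\in\mathcal S(X,u)}f_{p,\Lambda}(c/p)\prod_{q\mid c/p}g_q(c/q)\ll\frac{|\mathcal S(X,u)|}{\sqrt{\log u}},$$
*with an absolute implied constant. (The finitely many $c$ for which $f_{p,\Lambda}$ is undefined are omitted.)*

**Theorem 3.** *Fix $r\ge6$ and $1<\alpha<4/3$. Let $P_1=N^\alpha$ and $P_2=P_3=N$. For $4\le i\le r$ let*
$$(\log N)^{10}\le P_i\le\exp\big((\log N)^{1/4}\big),$$
*with these $r-3$ intervals $(P_i,2P_i]$ pairwise disjoint. Let $c=p_1\cdots p_r$, where $p_i\in(P_i,2P_i]$ run over distinct primes. As $N\to\infty$, the tuple*
$$\big(\Theta_{p_1}(c/p_1),\dots,\Theta_{p_r}(c/p_r)\big)$$
*equidistributes with respect to $\mu^{\otimes r}$. In particular, $\mathrm{Kl}_2(1;c)$ converges in law to a product of $r$ independent Sato–Tate variables.*

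Theorem 3 proves the conjectured law on boxes, not on the set of all $c\le X$ with $r$ prime factors. Theorem 1 does not give density exactly $1/2$ among all moduli. Katz's conjecture for primes remains open.

### Method

The key idea behind the Type II estimate in [FKM] is that a non-exceptional sheaf correlates with only boundedly many of its dilates. There the modulus is fixed and the argument is factored. Here we factor the modulus, as $c=pwlmn$ with $m\asymp n$, and treat every local factor except the one at $p$ as unknown.

The sum then becomes a bilinear form on a graph of Farey fractions, with edges labelled by $l$. The unknown factors at $m$ and $n$ sit on the vertices, so they do not affect the operator norm. Paucity of correlations shows that the factor at $p$ behaves like independent random weights on the edges. The matrix is a band matrix, so short closed walks suffice to control the bilinear form.

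I borrow three further ideas. Goursat's lemma is used as in Katz's work and [FKM2]. The use of small prime factors to create a graph is inspired by Tao [Ta] and Helfgott–Radziwiłł [HR]. Section 5 adapts the Fourier method of Maier and Tenenbaum [MT] for finding close divisors.

In Sections 2–4, implied constants may depend on the family, the representations and the fixed parameters.

## 2. Correlations

We use [FKM, Proposition 3.1] in the following form. Let $t$ be the trace function of a geometrically irreducible sheaf modulo $p$ of weight 0 and rank at least 2. Then
$$\sum_x\overline{t(ax)}\,t(x)\ll\sqrt p\tag{2}$$
for all but $O(1)$ values $a\in\mathbf F_p^\times$. Both constants depend only on the conductor.

**Lemma 4.** *Let $f=f_{p,\Lambda}$ with $p$ large. There is a set $\Gamma_p\subset\mathbf F_p^\times$ of size $O(1)$ with the following property. Let $j\in\{1,2\}$, $h\in\mathbf F_p$ and $f_1,\dots,f_k\in\{f,\bar f\}$. Let $a_1,\dots,a_k\in\mathbf F_p^\times$ satisfy $a_i/a_1\notin\Gamma_p$ for all $i\ge2$. Then*
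$$\sum_{\lambda\in\mathbf F_p^\times}e(h\lambda/p)\prod_{i=1}^kf_i(a_i\lambda^j)\ll\sqrt p,$$
*uniformly in $k$.*

*Proof.* The adjoint sheaf $\operatorname{Ad}\mathcal F_p$ is geometrically irreducible, of rank $\dim G\ge3$ and bounded conductor. Let $t$ be its trace function. Let $\Gamma_p$ be the set of $a$ for which $[\times a]^*\operatorname{Ad}\mathcal F_p$ is geometrically isomorphic to $\operatorname{Ad}\mathcal F_p$. For such $a$, Schur's lemma gives $t(ax)=\zeta t(x)$ on $\mathbf F_p^\times$ with $|\zeta|=1$. Since $\sum|t(x)|^2=p+O(\sqrt p)$, (2) gives $|\Gamma_p|\ll1$.

Put $\mathcal F_{(i)}=[\times a_i]^*\mathcal F_p$, and let $H\subset G^k$ be the geometric monodromy group of $\bigoplus_i\mathcal F_{(i)}$. The algebra $\operatorname{Lie}H$ surjects onto each factor $\operatorname{Lie}G$, so it is semisimple. The $i$-th projection is an isomorphism on one simple ideal $\mathfrak a_i$ and kills the others. This ideal is $H$-stable, and the corresponding sheaf is $\operatorname{Ad}\mathcal F_{(i)}$. The hypothesis therefore gives $\mathfrak a_1\ne\mathfrak a_i$ for all $i\ge2$. Hence
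$$H^\circ\supset G\times1\times\dots\times1.$$

The summand is $(\dim\Lambda)^{-k}$ times the trace function of a weight 0 sheaf of rank $(\dim\Lambda)^k$ on $\mathbf G_m$. Pulling back by $\lambda\mapsto\lambda^j$ and trivializing the additive character replace the fundamental group by a subgroup of finite index, which does not change $H^\circ$. As $\Lambda$ is nontrivial and irreducible, there are no coinvariants, so $H^2_c=0$.

The slopes of a tensor product are at most the largest slope of its factors, so they are $O(1)$ here. The Euler–Poincaré formula gives
$$\dim H^1_c=\mathrm{Swan}_0+\mathrm{Swan}_\infty\ll(\dim\Lambda)^k.$$
Deligne's theorem [De] finishes the proof. ∎

We also need a variant of the Type II bound of [FKM].

**Lemma 5.** *Let $s$ be a product of one or two distinct large primes, and let $F(x)=\prod_{q\mid s}f_{q,\Lambda_q}(b_qx)$ with $q\nmid b_q$. Let $\mathcal A$ be a finite set of integers coprime to $s$, with at most $\kappa|\mathcal A|$ elements in any residue class modulo any prime $q\mid s$. For $a\in\mathcal A$, let $g_a$ be bounded by 1 and periodic, with period at most $W$ and coprime to $s$. Then*
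$$\sum_{P<x\le2P}\Big|\sum_{a\in\mathcal A}g_a(x)F(ax)\Big|\ll P|\mathcal A|\Big(\kappa+\frac1{\sqrt s}+\frac{W^2\sqrt s\log s}{P}\Big)^{1/2}.$$

*Proof.* Apply Cauchy's inequality and expand the square. There are $O(\kappa|\mathcal A|^2)$ pairs $(a,a')$ with $a'/a\in\Gamma_q$ for some $q\mid s$, and each contributes $O(P)$.

For any other pair, Lemma 4 and the Chinese remainder theorem bound every complete additive twist of $F(ax)\overline{F(a'x)}$ by $O(\sqrt s)$. Split $x$ into at most $W^2$ progressions on which $g_a\overline{g_{a'}}$ is constant, and complete the sums. The pair contributes $O(Ps^{-1/2}+W^2\sqrt s\log s)$. ∎

## 3. A multilinear estimate in the modulus

**Lemma 6.** *Consider a graph of maximum degree at most $D\ge3$, and suppose $k\log D\le D$. At most $(C_0D)^k$ closed walks of length $2k$ from a given vertex use no edge exactly once. Here $C_0$ is absolute.*

*Proof.* We use Bandeira–van Handel [BvH, Corollary 3.12 and Remark 3.13]. Let $\Xi$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, centred and bounded by 2. If the variances in each row sum to at most $\sigma^2$, then
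$$\mathbb P(\|\Xi\|\ge C\sigma+t)\le ne^{-t^2/C}\qquad(t\ge0),$$
with $C$ absolute.

The walks stay in a ball with $n\le D^{k+1}\le e^{2D}$ vertices. Give its edges independent weights, equal to $2$ with probability $1/3$ and to $-1$ otherwise. Their mean is 0 and all their higher moments are at least 1. So the number of walks in question is at most $\mathbb E(\Xi^{2k})_{vv}\le\mathbb E\|\Xi\|^{2k}$, where $\Xi$ is the weighted adjacency matrix. Integrating the tail bound gives at most $(C'(D+k))^k$, and $k\le D$. ∎

**Proposition 7.** *Fix $0<\delta<1$ and let $N$ be large. Let $p$ be prime, let $w,Q$ be positive integers with $p\nmid wQ$, and let $\mathcal L$ be a set of at most $d$ divisors of $Q$. Assume*
$$p\ge N^\delta,\quad w^2p^{3/2}\le N^{2-\delta},\quad\log Q\le(\log N)^{0.99},\quad\log N\le d\le(\log N)^{15}.$$
*Let $\mathcal M\subset(N,20N]$ be a set of at most $\kappa N$ integers coprime to $Q$, where $\kappa\ge1/\log N$. Let $A_m$, $B_n$, $E_l$ be arbitrary functions bounded by 1, periodic modulo $m$, $n$, $wQ$ respectively. Then, with $f=f_{p,\Lambda}$,*
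$$T:=\sum_{l\in\mathcal L}\ \sum_{\substack{m,n\in\mathcal M\\(m,n)=1}}f(wlmn)\,E_l(mn)\,A_m(ln)\,B_n(lm)\ll\kappa\sqrt d\,N^2.$$

For fixed $p,w$ and squarefree $c=pwlmn$, any product $\prod_{q\mid c/p}g_q(c/q)$ has the shape $E_l(mn)A_m(ln)B_n(lm)$. Indeed, one takes
$$A_m(x)=B_m(x)=\prod_{q\mid m}g_q(pwxm/q),\qquad E_l(x)=\prod_{q\mid wl}g_q(pxwl/q).\tag{3}$$

*Proof.* Put $k=\lceil(\log N)^{0.99}\rceil$, $D=20d$ and $R=1000kQ$. Then $Q$, $R$ and $D^{2k}$ are all $N^{o(1)}$, and $k\log D\le D$.

**Step 1: the graph.** Let $V_1,V_2$ be two copies of the set of reduced fractions in $\mathbf R/\mathbf Z$ with denominator in $(N,20N]$. Join $a/m\in V_1$ to $b/n\in V_2$ by an edge labelled $l\in\mathcal L$ if
$$\frac am-\frac bn\equiv\frac{Q}{lmn}\pmod1.\tag{4}$$
The endpoints determine the label. Condition (4) forces $an\equiv Q/l\pmod m$ and $bm\equiv-Q/l\pmod n$. So one endpoint and the label leave at most 20 choices for the other endpoint, and all degrees are at most $D$.

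Let $M$ be the $V_1\times V_2$ matrix with entry $f(wlmn)E_l(mn)$ on this edge and 0 off the edges.

For $m,n\in\mathcal M$ and $l\in\mathcal L$, there is exactly one edge with these data if $(m,n)=1$, and none otherwise. On that edge, $ln\equiv Q\bar a\pmod m$ and $lm\equiv-Q\bar b\pmod n$. Hence $T=\mathbf x^{\mathsf T}M\mathbf y$, where
$$\mathbf x_{a/m}=1_{\mathcal M}(m)A_m(Q\bar a),\qquad\mathbf y_{b/n}=1_{\mathcal M}(n)B_n(-Q\bar b).$$
These vectors have entries bounded by 1 and squared norms $O(\kappa N^2)$.

**Step 2: reduction to a trace.** Cut the circle into $\lfloor N^2/Q\rfloor$ equal arcs, indexed cyclically. Let $\Pi_j$ be the projection onto the vertices in arc $j$. Distinct fractions are at least $(20N)^{-2}$ apart, so each arc contains $O(Q)$ vertices. By (4), edges join equal or neighbouring arcs. Thus
$$M=M_{-1}+M_0+M_1,\qquad M_s=\sum_j\Pi_jM\Pi_{j+s}.$$

By orthogonality of characters in $j$, each $M_s$ is an average of matrices $UMU'$ with $U,U'$ diagonal and unitary. The triangle inequality for the Schatten $2k$-norm gives
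$$\sum_j\|\Pi_jM\Pi_{j+s}\|^{2k}\le\operatorname{tr}(M_sM_s^*)^k\le\operatorname{tr}(MM^*)^k.$$

Put $b_j=\|\Pi_j\mathbf x\|^2+\|\Pi_{j+s}\mathbf y\|^2$. Then $b_j\ll Q$ and $\sum b_j\ll\kappa N^2$. By Hölder's inequality,
$$|\mathbf x^{\mathsf T}M_s\mathbf y|\le\sum_jb_j\|\Pi_jM\Pi_{j+s}\|\ll\kappa N^2\Big(\frac{Q\operatorname{tr}(MM^*)^k}{\kappa N^2}\Big)^{1/2k}.$$
Since $(Q/\kappa)^{1/2k}\ll1$, it suffices to prove
$$\operatorname{tr}(MM^*)^k\ll N^2(C_0D)^k.\tag{5}$$

The trace is a sum over closed walks of length $2k$ starting in $V_1$. The weight of a walk is the product of its matrix entries, alternately conjugated. By Lemma 6, the walks using no edge exactly once contribute $O(N^2(C_0D)^k)$. We show that the other walks contribute $o(N^2)$.

**Step 3: parametrizing walks.** Lift a walk to real fractions $a_i/m_i$, with $0<a_0/m_0<1$ and
$$a_im_{i+1}-a_{i+1}m_i=(-1)^iQ/l_i.$$
All the lifts lie within $2kQ/N^2=o(1)$ of the first. So the lifted walk is closed, and distinct lifts are distinct modulo 1.

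Write $m=m_0$, and choose $(a^*,m^*)$ with $a_0m^*-a^*m=1$ and $0<m^*<m$. Starting vertices correspond bijectively to coprime pairs $(m,m^*)$ in the region
$$N<m\le20N,\qquad0<m^*<m.\tag{6}$$

Write $(a_i,m_i)=s_i(a_0,m)+t_i(a^*,m^*)$. Then $|t_i|=|a_0m_i-a_im|\le800kQ$ and $|s_i|\le20+|t_i|$. Consequently, the closed walks from this vertex correspond bijectively to sequences of primitive vectors $(s_i,t_i)\in[-R,R]^2$, beginning and ending with $(1,0)$, such that
$$s_it_{i+1}-s_{i+1}t_i=(-1)^iQ/l_i\quad(l_i\in\mathcal L),\tag{7}$$
$$N<L_i(m,m^*)\le20N,\qquad\text{where }L_i(m,m^*)=s_im+t_im^*.\tag{8}$$
Only (8) depends on the starting vertex. The sequence alone determines which steps use the same edge.

Put $\eta=\delta/10$ and tile the region (6) by $O(N^{2\eta})$ squares of side $N^{1-\eta}$. Discard the squares that meet one of the $O(R^2)$ lines
$$sm+tm^*\in\{0,N,20N\},\qquad(s,t)\in\mathbf Z^2\cap[-R,R]^2,\quad(s,t)\ne(0,0).$$
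The walks starting in discarded squares contribute $O(R^2N^{2-\eta}D^{2k})=o(N^2)$.

Each remaining square lies inside (6), and all starting vertices in it have the same set of at most $D^{2k}$ sequences. For a fixed sequence, the weight of the walk, as a function of $v=(m,m^*)$, is $\Phi(v)\Psi(v)$. Here $|\Psi|\le1$, the function $\Psi$ is periodic modulo $W=wQ$, and
$$\Phi(v)=\prod_{i=0}^{2k-1}f_i(q_i(v)),\qquad q_i=wl_iL_iL_{i+1},\qquad f_i\in\{f,\bar f\}.$$

**Step 4: cancellation.** Suppose that step $i_0$ uses an edge which no other step uses. We claim that $q_{i_0}$ is not proportional modulo $p$ to any other $q_i$.

Since $p>2R^2$ and the vectors $(s_i,t_i)$ are primitive, two forms $L_i,L_j$ that are proportional modulo $p$ satisfy $L_i=\pm L_j$. By (8) they are then equal. So if $q_i$ is proportional to $q_{i_0}$, the two steps have the same unordered pair of endpoint vectors. The sign in (7) determines which endpoint lies in $V_1$, so the two steps use the same edge. This proves the claim.

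A nonzero binary quadratic form vanishes on at most two lines through the origin of $\mathbf F_p^2$. Hence, outside $O(k)$ such lines, every $q_i(v)$ is nonzero and $q_i(v)/q_{i_0}(v)\notin\Gamma_p$ for all $i\ne i_0$. Apply Lemma 4 with $j=2$ on each remaining line. For all $h\in\mathbf F_p^2$ this gives
$$\sum_{v\in\mathbf F_p^2}\Phi(v)e(h\cdot v/p)\ll p^{3/2}+kp\ll p^{3/2}.$$
By completion, the sum of $\Phi$ over a product of two progressions, each with at most $Z+1$ terms and with difference prime to $p$, is
$$\ll p^{3/2}(Z/p+\log p)^2.\tag{9}$$

Detect the condition $(m,m^*)=1$ by Möbius inversion over $g\mid(m,m^*)$. The terms with $g>N^\eta$ contribute $O(D^{2k}N^{2-\eta})$ in total. For $g\le N^\eta<p$, fix $v/g$ modulo $W$, which makes $\Psi$ constant, and apply (9). Summing over sequences, squares, $g$ and residue classes gives
$$\ll D^{2k}N^{2\eta}\sum_{g\le N^\eta}W^2p^{3/2}\Big(\frac{N^{1-\eta}}{gWp}+\log p\Big)^2\ll N^{o(1)}\big(N^2p^{-1/2}+N^{3\eta}w^2p^{3/2}\big).$$
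This is $o(N^2)$, which proves (5). ∎

## 4. Proof of Theorem 3

For the trivial representation put $f_{p,1}\equiv1$. By Weyl's criterion, we must show that $\prod_if_{p_i,\Lambda_i}(c/p_i)$ has mean $o(1)$ whenever the irreducible representations $\Lambda_i$ are not all trivial. Tuples with $p_2=p_3$ are negligible and may be included when convenient.

**Case 1: $\Lambda_1$ is nontrivial.** Fix $p=p_1$ and $w=p_7\cdots p_r=N^{o(1)}$, with $w=1$ if $r=6$. Put $t=\lfloor(\log N)^{0.7}\rfloor$. For $i=4,5,6$, split the primes in $(P_i,2P_i]$ into groups of size $t$, with at most one smaller group.

Choose one group from each of the three intervals. Let $\mathcal L$ be the resulting set of products $p_4p_5p_6$, and let $Q$ be the product of all primes in the three groups. Then $\log Q\ll(\log N)^{0.95}$.

Take $d=t^3$ and $\kappa=2/\log N$, and let $\mathcal M$ be the set of primes in $(N,2N]$. Since $\alpha<4/3$, Proposition 7 applies with the functions (3). It bounds the sum over $p_2,\dots,p_6$ by
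$$\ll\frac{t^{3/2}N^2}{\log N}\ll t^3\Big(\frac N{\log N}\Big)^2(\log N)^{-0.05}.$$
Summing over the groups, $p$ and $w$, the mean is $O((\log N)^{-0.05})$.

**Case 2: $\Lambda_1$ is trivial, but $\Lambda_2$ or $\Lambda_3$ is not.** Apply Lemma 5 with $x=p_1$ and $a=p_4$, the other primes being fixed. Let $s$ be the product of those $p_i$, $i\in\{2,3\}$, for which $\Lambda_i$ is nontrivial. The remaining factors have period $p_4\cdots p_r=N^{o(1)}$ in $x$.

We have $\kappa=1/|\mathcal A|\ll(\log N)^{-9}$, $s>N$ and $\sqrt s/P_1\ll N^{1-\alpha}$. Dropping the primality of $x$ costs a factor $O(\log N)$. The mean is therefore $O((\log N)^{-7/2})$.

**Case 3: $\Lambda_1,\Lambda_2,\Lambda_3$ are trivial.** Choose $j\ge4$ with $\Lambda_j$ nontrivial. Apply Lemma 5 with $x=p_1$, $a=p_2$ and $s=p_j$. Again $W=N^{o(1)}$. Now $\kappa\ll(\log N)/s$ and $(\log N)^{10}\le s\le N^{o(1)}$, so the mean is $O((\log N)^{-3/2})$. ∎

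## 5. Balanced factorizations of friable integers

To apply Proposition 7 to friable moduli, we need factorizations with $m\asymp n$, weighted so that most moduli receive nearly the same total weight.

In this section $u$ is fixed and larger than an absolute constant, and $X\to\infty$. Implied constants are absolute once $X$ is large in terms of $u$. The letters $p,q,r$ denote primes. Put
$$\mathcal S=\mathcal S(X,u),\quad y=X^{1/u},\quad Y=\log y,\quad x_r=\frac{\log r}Y,\quad\varepsilon=(\log u)^{-1/2},$$
$$J=\lfloor0.99\log Y\rfloor,\qquad z=y^{e^{-J-1}}.$$
Thus $\log z\asymp Y^{0.01}$. For $0\le i\le J$, let $\mathcal P_i$ be the set of primes with $e^{-i-1}<x_r\le e^{-i}$. Let $\omega_i(c)$ count the prime factors of $c$ in $\mathcal P_i$, and let $c_0$ be the product of the prime factors of $c$ up to $z$.

Call $c\in\mathcal S$ *good* if the following hold.

* **(G1)** We have $c>X/y$, $c_0\le y$ and $\sum_i\omega_i(c)\le2\log\log X$. Moreover $c_0$ has at least 16 prime factors above $(\log X)^2$.
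* **(G2)** We have $2\le\omega_0(c)\le(1+\varepsilon)u+2$ and $\sum_{i\ge1}e^{-i}\omega_i(c)\le\varepsilon u$.
* **(G3)** For $1\le i\le J$, we have $\omega_1(c)+\dots+\omega_i(c)\ge0.95\,i-\sqrt u$.

For good $c$ with largest prime factor $p$, form random coprime integers $m,n$ by the following independent choices.

* Each prime factor of $c/p$ in $\mathcal P_0$ goes to $m$ or to $n$, with probability $1/2$ each.
* Each prime factor in $\mathcal P_1\cup\dots\cup\mathcal P_J$ goes to $m$, to $n$, or to neither, with probability $1/3$ each.

Fix a smooth even function $\psi\ge0$ supported in $[-1,1]$ with $\int\psi=1$. Put
$$\mathcal R(c)=\mathbb E\,\psi(\log(m/n)).$$

**Proposition 8.** *All but $O(\varepsilon|\mathcal S|)$ elements of $\mathcal S$ are good, and*
$$\sum_{c\text{ good}}\big|Y\sqrt{2\pi u}\,\mathcal R(c)-1\big|\ll\varepsilon|\mathcal S|.$$

*Proof.* **Step 1: comparison with independent primes.** Define $\xi>0$ by $e^\xi=1+u\xi$, so that $\xi\sim\log u$. Put $\sigma=1-\xi/Y$.

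Let $\mathbf b$ be a random squarefree integer which contains each prime $r\le y$ independently with probability $\varpi_r=1/(1+r^\sigma)$. Then $\mathbb P(\mathbf b=b)=b^{-\sigma}/Z$, where
$$Z=\prod_{r\le y}(1+r^{-\sigma})\asymp Ye^{I},\qquad I=\int_0^\xi\frac{e^s-1}s\,ds.$$
De Bruijn's formula [Te, Chapter III.5] gives $\rho(u)\asymp u^{-1/2}e^{-u\xi+I}$. Therefore $X^\sigma Z\ll\sqrt u\,Y|\mathcal S|$.

If $\omega_0(c)\ge2$, write $c=pqb$, where $p>q$ are the two largest prime factors. Given $q$ and $b$, Chebyshev's bound shows that the number of possible $p\in\mathcal P_0$ is
$$\ll Y^{-1}\min(y,X/qb)\le Y^{-1}e^\xi(X/qb)^\sigma.$$
We also have $q^{-\sigma}\le e^\xi/q$ and $\sqrt u\,e^{2\xi}\ll u^3$. So for any function $H\ge0$,
$$\sum_{\substack{c\in\mathcal S\\\omega_0(c)\ge2}}H(q,b)\ll u^3|\mathcal S|\sum_{q\in\mathcal P_0}\frac{\mathbb E\,H(q,\mathbf b)}q.\tag{10}$$

The prime number theorem with its classical error term gives
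$$\sum_{a<x_r\le a'}\varpi_re^{i\tau x_r}=\int_a^{a'}e^{\xi s+i\tau s}\frac{ds}s+o(1),\tag{11}$$
uniformly for $e^{-J-1}\le a<a'\le1$ and $|\tau|\le2Y^2$. Indeed, the error is $O_u(Y^{O(1)}e^{-c\sqrt{\log z}})$ for some constant $c>0$. In particular,
$$\mathbb E\,\omega_0(\mathbf b)=u(1+O(\varepsilon^2)),\qquad0.999\le\mathbb E\,\omega_i(\mathbf b)\ll e^{\xi/e}\ll u^{0.4}\quad(i\ge1).$$

**Step 2: most moduli are good.** Condition (G1) fails for only $o(X)$ squarefree integers $c\le X$. This follows from the Turán–Kubilius inequality and the bound $\sum_{c\le X}\log c_0\ll X\log z$.

Suppose $\omega_0(c)\le1$. Then removing at most one prime from $c$ leaves a $y^{1/e}$-friable integer. The number of such $c$ is $\ll X\rho(e(u-1))\ll\varepsilon|\mathcal S|$, since $\log\rho(u)\sim-u\log u$.

For the other conditions, exponential moments give
$$\mathbb P\big(\omega_0(\mathbf b)>(1+\varepsilon)u\big)\le e^{-\varepsilon^2u/10},$$
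$$\mathbb P\Big(\sum_{i\ge1}e^{-i}\omega_i(\mathbf b)>\varepsilon u\Big)\le e^{-\varepsilon u+O(u^{0.4})}.$$
In the same way, the probability that $\mathbf b$ violates (G3) at index $i$ is at most
$$\exp\big(0.01(0.95\,i-\sqrt u)-0.999(1-e^{-0.01})\,i\big)\le e^{-0.01\sqrt u-0.0004\,i}.$$
These probabilities sum to $O(e^{-0.01\sqrt u})$. The first assertion now follows from (10).

**Step 3: low frequencies.** Let $c=pqb$ be good. Since $\psi$ is even, we may condition on $q\mid m$. Fourier inversion gives
$$\mathcal R(c)=\frac1{2\pi}\int\widehat\psi(t)\,q^{it}\phi_b(t)\,dt,\tag{12}$$
where
$$\phi_b(t)=\prod_{\substack{r\mid b\\r\in\mathcal P_0}}\cos(t\log r)\prod_{\substack{r\mid b\\r\in\mathcal P_1\cup\dots\cup\mathcal P_J}}\frac{1+2\cos(t\log r)}3.$$

Let $V$ be the sum of $x_r^2$ over the primes in the first product, plus $2/3$ of the corresponding sum for the second. Clearly $V\le u$. By (G1) and (G2), the first product has at most $(1+\varepsilon)u$ primes, and their $x_r$ sum to at least $u-4-\varepsilon u$. Cauchy's inequality then gives $V=u(1+O(\varepsilon))$.

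For $|\tau|\le1$, Taylor expansion gives
$$\phi_b(\tau/Y)=e^{-V\tau^2/2+O(u\tau^4)},\qquad0<\phi_b(\tau/Y)\le e^{-V\tau^2/4}.$$
Also $\widehat\psi(\tau/Y)q^{i\tau/Y}=1+O(|\tau|)$. So the range $|t|\le1/Y$ contributes
$$\frac{1+O(\varepsilon)}{Y\sqrt{2\pi u}}\tag{13}$$
to (12).

**Step 4: high frequencies.** The rest of (12) equals $h_b(\log q)$, where
$$h_b(x)=\frac1{2\pi}\int_{|t|>1/Y}\widehat\psi(t)\phi_b(t)e^{itx}\,dt.$$
The primes $q\in\mathcal P_0$ with $\log q$ in a given unit interval satisfy $\sum1/q\ll1/Y$. On that interval, $\sup|h_b|^2\ll\int(|h_b|^2+|h_b'|^2)$. Plancherel's formula therefore gives
$$\sum_{q\in\mathcal P_0}\frac{|h_b(\log q)|^2}q\ll\frac1Y\int_{|t|>1/Y}(1+t^2)|\widehat\psi(t)|^2\phi_b(t)^2\,dt.\tag{14}$$

We claim that, for $1\le|\tau|\le Y^2$,
$$\mathbb E\big[1_{\mathrm{(G3)}}(\mathbf b)\,\phi_{\mathbf b}(\tau/Y)^2\big]\ll e^{-\sqrt u}\min(|\tau|,Y^{0.99})^{-1.04}.\tag{15}$$

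The primes in $\mathcal P_0$ are independent of the other primes and of (G3). By (11), they contribute the factor
$$\prod_{r\in\mathcal P_0}\big(1-\varpi_r\sin^2(\tau x_r)\big)\ll\exp\Big(-\int_{1-1/\xi}^1e^{\xi s}\sin^2(\tau s)\,ds\Big)\le e^{-c_1u/\xi^2},$$
with $c_1>0$ absolute. Here we used that $\sin^2(\tau s)$ has integral $\gg\xi^{-3}$ on this interval.

For the other primes, put $j=\min(J,\lfloor\log|\tau|\rfloor)$ and $\mathcal P=\mathcal P_1\cup\dots\cup\mathcal P_j$. Bound the factors from primes outside $\mathcal P$ by 1. Under (G3), what remains is at most
$$3^{\sqrt u-0.95j}\prod_{r\mid\mathbf b,\ r\in\mathcal P}\frac{(1+2\cos\tau x_r)^2}3.$$
The last product has expectation at most
$$\exp\Big(\sum_{r\in\mathcal P}\varpi_r\big(\tfrac43\cos\tau x_r+\tfrac23\cos2\tau x_r\big)\Big).$$
By (11) and integration by parts, this exponent is $O(1+e^{\xi/e}e^j/|\tau|)=O(u^{0.4})$. Since $0.95\log3>1.04$, and $u/\xi^2$ is much larger than $\sqrt u$, the claim (15) follows.

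Now combine (10), (14) and (15). Use $0.99\cdot1.04>1$, and the rapid decay of $\widehat\psi$ for $|t|>Y$. We obtain
$$\sum_{c\text{ good}}|h_b(\log q)|^2\ll u^3e^{-\sqrt u}\,|\mathcal S|\,Y^{-2}.$$
Together with (13) and Cauchy's inequality, this proves the proposition. ∎

## 6. Proofs of Theorems 2 and 1

### Proof of Theorem 2

We may assume that $u$ is large. Let $\mathcal K(c)$ be the summand, so that $|\mathcal K(c)|\le1$. By Proposition 8, it suffices to prove
$$\sum_{c\text{ good}}\mathcal K(c)\mathcal R(c)\ll X(\log X)^{-3},\tag{16}$$
where constants may now depend on $u$, $\Lambda$ and the family.

**Decomposition.** Expand the expectation defining $\mathcal R(c)$, and write $c=pwlmn$. Here $l$ is the product of the 16 largest prime factors of $c_0$. The factor $w$ is $c_0/l$ times the primes sent to neither $m$ nor $n$. By (G1) and (G2), $wl\le y^{1+\varepsilon u}$.

Fix the vector $(\omega_i(c))_{0\le i\le J}$. There are at most
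$$2^{J+1+2\log\log X}\ll(\log X)^{2.1}$$
choices. This vector decides (G2) and (G3). It also determines the probability of each factorization, which is at most 1.

Put $t=\lfloor(\log X)^{0.9}\rfloor$ and $d=t^{16}$. Within each dyadic interval, split the primes in $((\log X)^2,z]$ into groups of size $t$, with at most one smaller group. Sort the integers $l$ into families $\mathcal L$, according to the groups containing their 16 primes, taken in increasing order.

Each family has at most $d$ elements. They all divide the product $Q$ of the primes in these groups, and $\log Q\le16t\log z\ll(\log X)^{0.91}$.

Let $L$ be the product of the least elements of the 16 groups, so that $l\ge L$ on $\mathcal L$. The sum of $t/(\text{least element})$ over all groups is $O(\log\log X)$. Hence
$$\sum_{\mathcal L}d/L\ll(\log\log X)^{16}.\tag{17}$$

Now fix $p$, $w$, $\mathcal L$, and a power of two $N$ with $m\in(3N,6N]$. The support of $\psi$ lets us restrict to $n\in(N,20N]$. If any terms remain, then
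$$pwLN^2\le X,\qquad X/y\le120\,y^{2+\varepsilon u}N^2.$$
For large $u$ it follows that $N\ge X^{2/5}$ and $w^2p^{3/2}\le N$. Also $p\ge N^{1/(eu)}$ and $p\nmid wQ$. So the size hypotheses of Proposition 7 hold with $\delta=1/(eu)$.

**Separation of variables.** The remaining conditions on $c_0$, and the requirement that $l$ consist of its largest primes, now involve $l$ alone. The integers $m$ and $n$ must each be squarefree, coprime to $w$, and composed of primes in $(z,p)$. In particular they are coprime to $Q$. All these conditions can be absorbed into $E_l$, $A_m$ and $B_n$.

Apart from $(m,n)=1$, three things still link the variables.

1. The values $\omega_i(m)+\omega_i(n)$ are prescribed. We detect this by averaging characters over $(\mathbf R/\mathbf Z)^{J+1}$, at no cost.
2. The factor $\psi(\log(m/n))$ is separated by Fourier inversion, at cost $O(1)$.
3. The condition $X/y<pwlmn\le X$ is separated at cost $O(\log X)$. On positive integers $c$, its indicator equals $\int h(v)c^{iv}\,dv$ for some $h$ with $\int|h|\ll\log X$ [IK, Lemma 13.11].

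**Conclusion.** By (3), each resulting sum has the form treated in Proposition 7, with $\kappa=20$. It is therefore $O(\sqrt d\,N^2)$. Summing over $N$ gives $O(\sqrt d\,X/(pwL))$. By (17), the left side of (16) is
$$\ll(\log X)^{3.1}\frac X{\sqrt d}\sum_{p\in\mathcal P_0}\frac1p\sum_{w\le X}\frac1w\sum_{\mathcal L}\frac dL\ll X(\log X)^{4.1-7.2}(\log\log X)^{16}.$$
This proves (16). ∎

### Proof of Theorem 1

For even $\nu$, the substitution $x_i\mapsto-x_i$ shows that $\mathrm{Kl}_\nu(a;q)$ is real. For $q$ prime and $q\nmid a$ it is nonzero, because the unnormalized sum is congruent to $(q-1)^{\nu-1}\equiv-1$ modulo the prime $1-e(1/q)$.

Put $g_q(x)=\operatorname{sgn}\mathrm{Kl}_\nu(\bar x^\nu;q)$ for $x\ne0$, and $g_q(0)=0$. On $K=\mathrm{USp}_\nu$ put $\varphi=-\operatorname{sgn}\operatorname{tr}$. By (1),
$$\operatorname{sgn}\mathrm{Kl}_\nu(1;c)=\varphi(\Theta_p(c/p))\prod_{q\mid c/p}g_q(c/q).$$

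The function $\varphi$ has mean zero because $-1\in K$, and it is continuous outside a closed null set. Let $\eta>0$. By the Peter–Weyl theorem there are finite linear combinations $\varphi_0,\varphi_1$ of irreducible characters with
$$|\varphi-\varphi_0|\le\varphi_1,\qquad\int\varphi_1\,d\mu\le\eta.$$
In particular $|\int\varphi_0\,d\mu|\le\eta$.

Apply Theorem 2 to the nontrivial characters in $\varphi_0$ with the functions $g_q$ above, and to those in $\varphi_1$ with $g_q\equiv1$. This gives
$$\limsup_{X\to\infty}\frac1{|\mathcal S(X,u)|}\Big|\sum_{c\in\mathcal S(X,u)}\operatorname{sgn}\mathrm{Kl}_\nu(1;c)\Big|\le2\eta+O_{\eta,\nu}\big((\log u)^{-1/2}\big).$$
Letting $u\to\infty$ and then $\eta\to0$ proves the first assertion.

Finally, fix one sufficiently large $u$. For all large $X$, each sign then occurs for at least $|\mathcal S(X,u)|/3\gg_\nu X$ moduli. ∎

## References

[BvH] A. Bandeira, R. van Handel, *Sharp nonasymptotic bounds on the norm of random matrices with independent entries*, Ann. Probab. 44 (2016).

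[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[FKM] É. Fouvry, E. Kowalski, Ph. Michel, *Algebraic trace functions over the primes*, Duke Math. J. 163 (2014).

[FKM2] É. Fouvry, E. Kowalski, Ph. Michel, *A study in sums of products*, Phil. Trans. R. Soc. A 373 (2015).

[FKMS] É. Fouvry, E. Kowalski, Ph. Michel, W. Sawin, *Lectures on applied ℓ-adic cohomology*, arXiv:1712.03173.

[FM] É. Fouvry, Ph. Michel, *Sur le changement de signe des sommes de Kloosterman*, Ann. of Math. 165 (2007).

[HR] H. Helfgott, M. Radziwiłł, *Expansion, divisibility and parity*, arXiv:2103.06853.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[JL] Y. Jiang, Y.-K. Lau, *Mixed moments of arithmetic functions and Kloosterman sums*, arXiv:2610.10372.

[Ka1] N. Katz, *Sommes exponentielles*, Astérisque 79 (1980).

[Ka2] N. Katz, *Gauss Sums, Kloosterman Sums, and Monodromy Groups*, Princeton University Press, 1988.

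[Ku] N. Kuznetsov, *The Petersson conjecture for cusp forms of weight zero and the Linnik conjecture. Sums of Kloosterman sums*, Mat. Sb. 111 (1980).

[LZ] H. Li, M. Zhong, *Quantitative three-point oscillations of Kloosterman sums with semiprime moduli*, arXiv:2612.05087.

[MT] H. Maier, G. Tenenbaum, *On the set of divisors of an integer*, Invent. Math. 76 (1984).

[Mi] Ph. Michel, *Autour de la conjecture de Sato–Tate pour les sommes de Kloosterman I*, Invent. Math. 121 (1995).

[Ta] T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).

[Te] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, 3rd ed., AMS, 2015.

[Xi] P. Xi, *Horizontal moments of Kloosterman sums and a density version of sieves*, arXiv:2610.11083.

[XL] Y. Xiao, H. Li, *Selberg sieve weights and sign changes of Kloosterman sums II*, arXiv:2609.24255.
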